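\documentclass[a4paper]{amsart}
\usepackage{amssymb, booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rmt}{\mathrm{t}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\spn}{\mathrm{sp}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
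\DeclareMathOperator{\Nm}{Nm}
\newcommand{\cf}{\textit{cf}}

\title[Schur Indices of Symplectic and Orthogonal Groups]
{On the Schur Indices of Finite Symplectic and Orthogonal Groups of Odd Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schur index, Brauer class, Lusztig correspondence, theta correspondence}
\subjclass[2020]{Primary: 20C33; Secondary: 20C15, 16K50}

\begin{document}

\begin{abstract}
The Schur index of an irreducible character of a finite group is the order of a Brauer class over its field of values.
We determine this class for every irreducible character of $\Sp_{2n}(q)$, $\GSp_{2n}(q)$, $\rmO^\pm_N(q)$,
$\SO^\pm_N(q)$ and $\Omega^\pm_N(q)$, in all ranks and for all odd $q$.
It is trivial for $\GSp$, $\rmO$ and $\SO$, and it is the class of an explicit quaternion algebra for $\Sp$ and $\Omega$.
The proof transports Brauer classes along the parabolic induction and the finite theta correspondence,
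the two operations by which Pan normalizes the Lusztig parametrization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $q$ be a power of an odd prime $p$, let $G$ be a symplectic or an orthogonal group over $\F_q$,
and write $\cale(G)$ for its set of irreducible characters.
A character $\rho\in\cale(G)$ singles out a simple component of the group algebra $\Q G$.
This component is central simple over the field of values $\Q(\rho)$, so it has a class
\[
[\rho]\in\Br(\Q(\rho)).
\]
The order of $[\rho]$ is the \emph{Schur index} of $\rho$,
and the orders of its local invariants are the \emph{local Schur indices}.
In particular, $[\rho]=0$ if and only if $\rho$ is afforded by a representation over $\Q(\rho)$.

It is an old problem to find these classes for the finite classical groups.
The answer is known for $\GL_n(q)$ (\cf.~\cite{Zel}) and for $\mathrm{SL}_n(q)$ (\cf.~\cite{Tur}).
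For symplectic and orthogonal groups, Gow bounded the Schur indices by $2$ and found the local indices at the
real places (\cf.~\cite{Gow81}, \cite{Gow85}).
At the finite places, the results known to us concern either small ranks,
namely $\Sp_2(q)$ (\cf.~\cite{Jan}, and recently \cite{CP}) and $\Sp_4(q)$ (\cf.~\cite{Prz}),
or special characters: regular and semisimple characters (\cf.~\cite{Ohm}),
unipotent characters (\cf.~\cite{Lus02}) and Weil characters (\cf.~\cite{Gro} \S 13).
Here we treat all characters.
The first result is proved in Subsection~\ref{s:split}.

\begin{thm}\label{A}
Let $q$ be odd.
Every irreducible character of\/ $\rmO^\pm_N(q)$, $\SO^\pm_N(q)$ or $\GSp_{2n}(q)$ is afforded by a representation
over its field of values.
\end{thm}

For $\Sp_{2n}(q)$ some notation is needed.
We write Brauer groups additively.
Let $(a,b)$ be the class of the quaternion algebra with parameters $a,b$,
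and let $H_p$ be the class of the quaternion algebra over $\Q$ ramified exactly at $p$ and $\infty$.
The same symbols denote their images over larger fields.
Put $q^*=(-1)^{(q-1)/2}q$, and fix any injective homomorphism $\iota\colon\overline\F_q^\times\to\Qb^\times$.
For a semisimple element $s$ of the dual group $\SO_{2n+1}(q)$, put
\[
\Delta(s)=\prod_{\alpha\neq\pm1}(1+\iota(\alpha)),
\]
where $\alpha$ runs over the eigenvalues of $s$ other than $\pm1$, with multiplicities.

\begin{thm}\label{B}
Let $q$ be odd, and let $\rho$ be an irreducible character of\/ $\Sp_{2n}(q)$ in the Lusztig series of $s$.
Define $e\in\{0,1\}$ by $\rho(-1)=(-1)^e\rho(1)$.
Then $\Delta(s)\in\Q(\rho)$ and
\begin{equation}\label{eq:B}
[\rho]=e\,H_p+(q^*,\Delta(s))\qquad\text{in }\Br(\Q(\rho)).
\end{equation}
\end{thm}

The local indices are listed in Corollary~\ref{local}.
They can be nontrivial at arbitrarily many primes (\cf.~Corollary~\ref{all}).

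Next let $\Omega^\pm_N(q)$ be the kernel of the spinor norm on $\SO^\pm_N(q)$.
For a character of $\SO^\pm_N(q)$ in the Lusztig series of $s$,
the Lusztig correspondence attaches a partition to each pair $\{\alpha,\alpha^{-1}\}$ of eigenvalues
$\alpha\neq\pm1$ of $s$ (\cf.~Subsection~\ref{s:param}).
Let $\lambda$ be the partition formed by all the parts of these partitions,
let $c(\lambda)=\sum_{(i,j)\in\lambda}(j-i)$ be the sum of the contents of its boxes,
and let $2r$ be the multiplicity of the eigenvalue $1$ of $s$.

\begin{thm}\label{C}
Let $q$ be odd and $N\geq3$.
Let $\pi\in\cale(\Omega^\pm_N(q))$ and $K=\Q(\pi)$,
and let $\rho^\circ\in\cale(\SO^\pm_N(q))$ lie above $\pi$, with invariants $\lambda$ and $r$.
\begin{enumerate}
\item[(i)] If\/ $\Q(\rho^\circ)\subset K$, then $[\pi]=0$.
\item[(ii)] Otherwise $\Q(\rho^\circ)=K(\sqrt d)$ for some $d\in K^\times$, and
\[
[\pi]=\bigl(r+N|\lambda|+c(\lambda)\bigr)\,(q^*,d)\qquad\text{in }\Br(K).
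\]
\end{enumerate}
\end{thm}

Theorems~\ref{B} and~\ref{C} give all the local Schur indices of the simple groups $\PSp_{2n}(q)$ and
$\mathrm{P}\Omega^\pm_N(q)$ for $q$ odd.
We do not treat even $q$, nor those characters of the spin groups which do not factor through $\Omega^\pm_N(q)$.

\subsection{}
Our starting point is the work of Pan \cite{Pan1}.
He shows that the uniform projection determines the label $(x,\Lambda_1,\Lambda_2)$ of a character up to
transposing symbols, and that the parabolic induction and the theta correspondence remove this ambiguity.
We use the same two operations for an arithmetic purpose.
Both are multiplicity free.
Both are also defined over $\Q$, provided that the Galois action on the group algebra of a symplectic group
is twisted by similitudes.
This has two consequences.
\begin{itemize}
\item The twisted Galois action moves only the label $x$ (\cf.~Proposition~\ref{galois}).
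\item Up to sign, the twisted Brauer class of a character depends only on $x$ (\cf.~the proof of Theorem~\ref{main}).
\end{itemize}
So we may replace $\Lambda_1,\Lambda_2$ by any symbols we like, at the cost of enlarging the group.
For suitable large symbols the character occurs exactly once in a generalized Gelfand--Graev representation,
where its class can be computed.
The conclusion is that all the twisted classes vanish.
Theorem~\ref{B} is obtained by undoing the twist,
and Theorem~\ref{C} by using a second twist, made from the spinor norm.

Several ingredients come from earlier work.
The twist by a similitude appears for the complex conjugation in \cite{Gow85} and \cite{Vin}.
Induced characters of unipotent subgroups, extended by a torus, were applied to Schur indices by
Gow, Ohmori and Geck (\cf.~\cite{Gow81}, \cite{Ohm}, \cite{Gec}).
The criterion for multiplicity one which we use is Lusztig's \cite{Lus92}.
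It was exploited in \cite{GH}, and for cuspidal characters of classical groups in \cite{Tay18}.
The Galois action on the characters of these groups is studied in \cite{SFT} and \cite{Ruh},
and the rationality of the Weil representation and of the local theta correspondence in \cite{Tri}.
Lemma~\ref{weil} and Proposition~\ref{galois} are variants of those results, proved here in the form we need.

\subsection{}
Section 2 defines twisted Brauer classes and gives the rules for computing them.
Section 3 recalls Pan's parametrization and describes the Galois action on it.
Section 4 contains the multiplicity one result.
In Section 5 we prove the vanishing of the twisted classes and Theorem~\ref{A}.
Theorems~\ref{B} and~\ref{C} are proved in Sections 6 and 7.

\section{Twisted Brauer Classes}

\subsection{Twists and multipliers}
All modules are finite-dimensional over $\Qb$.
Let $K$ be a number field and $\calg_K=\mathrm{Gal}(\Qb/K)$.
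A \emph{twist} of a finite group $G$ over $K$ is a semilinear action $z\mapsto{}^\sigma z$ of $\calg_K$ on $\Qb G$
of one of the following two kinds:
\begin{itemize}
\item $\calg_K$ acts on $G$ through a continuous homomorphism $\calg_K\to\mathrm{Aut}(G)$;
\item ${}^\sigma g=\varepsilon(g)^{\eta(\sigma)}g$ for $g\in G$, where $\varepsilon\colon G\to\{\pm1\}$ is a character,
$d\in K^\times$, and $\sigma(\sqrt d)=(-1)^{\eta(\sigma)}\sqrt d$.
We call this the \emph{$(\varepsilon,d)$-twist}.
\end{itemize}
The \emph{trivial twist} ${}^\sigma g=g$ is of both kinds.
A twist gives an action on characters by $(\sigma*\rho)({}^\sigma z)=\sigma(\rho(z))$.
We call $\rho$ \emph{stable} if it is fixed by this action.
For the trivial twist we write $\sigma\rho$ instead of $\sigma*\rho$.

We say that a $\Qb G$-module $M$ has \emph{multiplier} $c$ if there are $\sigma$-semilinear bijections $A_\sigma$ of $M$,
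whose matrices are locally constant in $\sigma\in\calg_K$, such that
\[
A_\sigma z={}^\sigma z\,A_\sigma\quad(z\in\Qb G),\qquad A_\sigma A_\tau=c(\sigma,\tau)A_{\sigma\tau}
\]
with scalars $c(\sigma,\tau)$.
Then $c$ is a $2$-cocycle, with a class in $H^2(\calg_K,\Qb^\times)=\Br(K)$.
If $M$ is irreducible with stable character $\rho$,
then the $A_\sigma$ exist, and they are unique up to scalars by Schur's lemma.
We denote the resulting class by $b(\rho)$, or by $b_d(\rho)$ for an $(\varepsilon,d)$-twist.
If $b(\rho)=0$, the $A_\sigma$ can be rescaled so that $c=1$.
For the trivial twist, $b(\rho)$ is the obstruction to the Galois descent of $M$,
i.e., it is the image of $[\rho]$ in $\Br(K)$.
The sign convention in this identification will not matter, as all our answers are killed by $2$.

\begin{lem}\label{rules}
Let $\rho\in\cale(G)$ be stable.
\begin{enumerate}
\item[(i)] If $\rho$ occurs exactly once in a module with multiplier $c$, then $b(\rho)$ is the class of $c$.
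\item[(ii)] Let $H$ be a subgroup such that the twist preserves $\Qb H$.
If a stable $\pi\in\cale(H)$ occurs exactly once in $\rho|_H$, then $b(\pi)=b(\rho)$.
\item[(iii)] For a product twist on $G\times G'$ and a stable $\rho'\in\cale(G')$,
we have $b(\rho\otimes\rho')=b(\rho)+b(\rho')$.
\end{enumerate}
\end{lem}
\begin{proof}
The operators $A_\sigma$ preserve the isotypic component of a stable character, which gives (i).
For (ii), apply (i) to $H$ and a module affording $\rho$.
For (iii), take tensor products of the operators.
\end{proof}

By Frobenius reciprocity, (ii) applies in particular to a constituent of multiplicity one
in a parabolically induced character.

\subsection{Two computations of multipliers}
Let $\xi$ be the quadratic character of $\F_q^\times$.
Define $a_\sigma\in\F_p^\times$ by $\sigma(\zeta)=\zeta^{a_\sigma}$ for the $p$-th roots of unity $\zeta$.
The quadratic Gauss sum of $\F_q$ shows that
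\begin{equation}\label{eq:gauss}
\sigma(\sqrt{q^*})=\xi(a_\sigma)\sqrt{q^*}.
\end{equation}

\begin{lem}\label{whit}
Give $G$ the $(\varepsilon,d)$-twist.
Let $U$ be a $p$-subgroup, $\varphi$ a linear character of $U$ with $\varphi^p=1$,
and $t\colon\F_p^\times\to N_G(U)$ a homomorphism such that
\[
\varphi(t(a)ut(a)^{-1})=\varphi(u)^a,\qquad\varepsilon(t(a))=\xi(a)^m
\]
for all $a,u$ and some integer $m$.
If a stable $\rho\in\cale(G)$ occurs exactly once in $\Ind_U^G\varphi$, then $b_d(\rho)=m\,(q^*,d)$.
\end{lem}
\begin{proof}
Realize $\Ind_U^G\varphi$ by right translations on the functions $f$ with $f(ug)=\varphi(u)f(g)$, and put
\[
(A_\sigma f)(g)=\varepsilon(g)^{\eta(\sigma)}\,\sigma\bigl(f(t(a_\sigma)^{-1}g)\bigr).
\]
Because $\varepsilon$ is trivial on $U$ and $\sigma(\varphi(u))=\varphi(u)^{a_\sigma}$,
the function $A_\sigma f$ is in the same space.
Substitution gives $A_\sigma g=\varepsilon(g)^{\eta(\sigma)}gA_\sigma$ and
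$A_\sigma A_\tau=\xi(a_\sigma)^{m\eta(\tau)}A_{\sigma\tau}$.
By (\ref{eq:gauss}), the cocycle $\xi(a_\sigma)^{\eta(\tau)}$ is the cup product of the quadratic characters
attached to $q^*$ and $d$, so its class is $(q^*,d)$.
Now apply Lemma~\ref{rules}(i).
\end{proof}

Let $\gamma$ be any generator of $\F_q^\times$.
Write $a_\sigma=\gamma^{j(\sigma)}$ with $0\leq j(\sigma)<q-1$, and put
\[
\kappa(\sigma,\tau)=\frac{j(\sigma)+j(\tau)-j(\sigma\tau)}{q-1}\in\{0,1\}.
\]
For $y\in K^\times$, let $\langle y\rangle\in\Br(K)$ be the class of the cocycle $y^{\kappa(\sigma,\tau)}$.

\begin{lem}\label{cyclic}
We have $\langle-1\rangle=H_p$ and $\langle y^{(q-1)/2}\rangle=(q^*,y)$.
If $w\in\Qb$ and $w^{q-1}=y\in K^\times$,
then the cocycle $(\sigma(w)/w)^{-j(\tau)}$ has class $\langle y\rangle$.
\end{lem}
\begin{proof}
The class $\langle y\rangle$ is the bilinear symbol $(\phi,y)$ of \cite{Ser} chapter XIV \S 1,
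for the character $\phi=j/(q-1)\colon\calg_K\to\Q/\mathbb Z$.
By (\ref{eq:gauss}), $\frac{q-1}{2}\phi$ is the quadratic character attached to $q^*$,
and this gives the second equality.
For the first we may take $K=\Q$.
At a prime $\ell\neq p$, the character $\phi$ is unramified and $-1$ is a unit, so the invariant is $0$.
At $\infty$, the character $\phi$ is nontrivial and $-1<0$, so the invariant is $\frac12$.
By reciprocity the invariant at $p$ is $\frac12$.
Finally, the coboundary of $\sigma\mapsto w^{j(\sigma)}$ is $y^{\kappa(\sigma,\tau)}(\sigma(w)/w)^{j(\tau)}$.
\end{proof}

\section{Lusztig Parametrization and Galois Action}

\subsection{Symbols}
A \emph{symbol} $\Lambda=\binom AB$ is an ordered pair of finite sets of non-negative integers, up to the usual shift.
Its \emph{defect} is $\delta=|A|-|B|$.
Subtracting $0,1,2,\ldots$ from the entries of each row, taken in increasing order, gives a bi-partition $[\mu;\nu]$.
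The symbol is determined by $\delta$ and $[\mu;\nu]$,
and its \emph{rank} is $\rk\Lambda=|\mu|+|\nu|+\lfloor\delta^2/4\rfloor$.
We put $\Lambda^\rmt=\binom BA$, and we call $\Lambda$ \emph{degenerate} if $\Lambda^\rmt=\Lambda$.
Let $C_\delta$ be the symbol of defect $\delta$ with empty bi-partition.

For partitions, $\nu\preccurlyeq\mu$ means that $\mu_1\geq\nu_1\geq\mu_2\geq\nu_2\geq\cdots$.
If $\Lambda$ has even defect $\delta$, let $\calb(\Lambda)$ be the set of the symbols, of any rank,
whose defect $\delta'$ and bi-partition $[\mu';\nu']$ satisfy
\[
\begin{cases}
\delta'=-\delta+1,\quad\nu\preccurlyeq\mu',\quad\nu'\preccurlyeq\mu, & \text{if }\delta\equiv0\pmod4;\\
\delta'=-\delta-1,\quad\mu\preccurlyeq\nu',\quad\mu'\preccurlyeq\nu, & \text{if }\delta\equiv2\pmod4.
\end{cases}
\]

\begin{lem}\label{symb}
The set $\calb(\Lambda)$ is not empty.
If $\calb(\Lambda)=\calb(\Lambda^\rmt)$, then $\Lambda=\Lambda^\rmt$.
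\end{lem}
\begin{proof}
The choice $[\mu';\nu']=[\nu;\mu]$ is always allowed.
If $\calb(\Lambda)=\calb(\Lambda^\rmt)$, comparing defects gives $\delta=0$.
The largest $\nu'$ that occurs is then $\mu$ for $\Lambda$ and $\nu$ for $\Lambda^\rmt$, so $\mu=\nu$.
\end{proof}

\subsection{Pan's parametrization}\label{s:param}
Let $G$ be in one of the three families $\SO_{2n+1}(q)$, $\Sp_{2n}(q)$, $\rmO^\pm_{2n}(q)$, where $n\geq0$.
The set $\cale(G)$ is the union of the Lusztig series $\cale(G,s)$,
indexed by semisimple elements $s$ in the identity component of the dual group $G^*$.
A \emph{Lusztig correspondence} $\mathfrak L_s$ is a bijection from $\cale(G,s)$ to the set of unipotent characters of
$C_{G^*}(s)$ which matches, with the usual signs, the multiplicities in the Deligne--Lusztig characters
$R_{\mathbf T^*,s}$ and $R_{\mathbf T^*,1}$.

The centralizer of $s$ has a general linear or unitary factor for each orbit of eigenvalues $\alpha\neq\pm1$
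under inversion and Frobenius, and one factor for each of $-1$ and $1$.
So a choice of the $\mathfrak L_s$ labels the characters as $\rho_{x,\Lambda_1,\Lambda_2}$, where
\begin{itemize}
\item $x$ is a finitely supported function from $\overline\F_q^\times\smallsetminus\{\pm1\}$ to partitions with
$x(\alpha)=x(\alpha^{-1})=x(\alpha^q)$; here $|x(\alpha)|$ is the multiplicity of the eigenvalue $\alpha$,
and a partition with one part labels a trivial character;
\item $\Lambda_1$ and $\Lambda_2$ are symbols, attached to the eigenvalues $-1$ and $1$ respectively.
\end{itemize}
For $\SO_{2n+1}$ both defects are $\equiv1\pmod4$, and for $\rmO^\pm_{2n}$ both are even.
For $\Sp_{2n}$ the defect of $\Lambda_1$ is even and that of $\Lambda_2$ is $\equiv1\pmod4$.
Within a family, every such triple labels one character of one group.
We put $(-x)(\alpha)=x(-\alpha)$.
We let $\lambda(x)$ be the partition formed by all the parts of the $x(\alpha)$,
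with one $\alpha$ taken from each pair $\{\alpha,\alpha^{-1}\}$.

For $\Sp_{2n}$ and $\rmO^\pm_{2n}$, let $\rho^c$ be the conjugate of $\rho$ by a similitude with non-square factor.
For an orthogonal group, let $\sgn$ be the determinant and let $\spn$ be the spinor norm composed with $\xi$.
On a Levi subgroup $\GL_m(q)\times G_0$, the character $\spn$ restricts to $(\xi\circ\det)\otimes\spn$.

Fix a nontrivial additive character $\psi$ of $\F_q$ and a Witt tower of odd-dimensional quadratic spaces.
For a quadratic space $V$ and a symplectic space $W$, let $\omega$ be the restriction to $\rmO(V)\times\Sp(W)$ of
the Weil representation of $\Sp(V\otimes W)$ (\cf.~\cite{Ger}), normalized by a power of $\sgn$ as in \cite{MQZ} \S 1.
If $\dim V$ is odd, we restrict further to $\SO(V)\times\Sp(W)$.
Two irreducible characters are called \emph{partners} if their tensor product occurs in $\omega$.
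It then occurs exactly once (\cf.~\cite{Pan1} \S 5.1, \cite{MQZ} \S 1).

\begin{prop}[Pan]\label{pan}
Two Lusztig correspondences give a character the same label, up to transposing symbols of even defect.
They can be chosen so that the following hold for $\rho=\rho_{x,\Lambda_1,\Lambda_2}$.
\begin{enumerate}
\item[(i)] For $\Sp_{2n}$ and $\rmO^\pm_{2n}$, we have $\rho^c=\rho_{x,\Lambda_1^\rmt,\Lambda_2}$.
For $\rmO^\pm_{2n}$, we have $\rho\cdot\sgn=\rho_{x,\Lambda_1^\rmt,\Lambda_2^\rmt}$.
For $\SO_{2n+1}$ and $\rmO^\pm_{2n}$, we have $\rho\cdot\spn=\rho_{-x,\Lambda_2,\Lambda_1}$.
\item[(ii)] The parabolic induction of $\xi\otimes\rho$ (resp.~$\mathbf 1\otimes\rho$) from $\GL_1(q)\times G$
is the sum of the characters obtained by adding one box to the bi-partition of $\Lambda_1$ (resp.~$\Lambda_2$).
\item[(iii)] For $G=\Sp_{2n}(q)$, the partners of $\rho$ on the groups $\SO_{2n'+1}(q)$ are the characters
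$\rho_{-x,\Lambda_2,\Lambda'}$ with $\Lambda'\in\calb(\Lambda_1)$.
\item[(iv)] For $G=\rmO^\pm_{2n}(q)$, the partners of $\rho$ on the groups $\Sp_{2n'}(q)$ have first label $x$,
and the set of their third labels is $\calb(\Lambda_2)$.
\end{enumerate}
\end{prop}

This collects the results of \cite{Pan1} \S\S 6--9; see also \cite{Pan2}.
For $\Sp_{2n}$ we take the choice in \cite{Pan1} \S 9.3.
Statement (iv) is proved there for the choice in \S 9.4, but the two choices can differ only in the middle label.
Statement (ii) is given there for the sets of constituents, and the multiplicities follow by comparing degrees:
$\mathfrak L_s^{-1}$ multiplies degrees by the $p'$-part of the index of $C_{G^*}(s)$,
and the corresponding induced unipotent character is multiplicity free by the branching rule in type $B$.

\subsection{The standard twist}
Fix a polarization $W=X\oplus Y$ of the symplectic space.
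For $a\in\F_q^\times$, let $h_a\in\GSp(W)$ act by $a$ on $X$ and by $1$ on $Y$, and write $h_\sigma=h_{a_\sigma}$.
The \emph{standard twist} is defined over $\Q$ by
\[
{}^\sigma g=\begin{cases}
h_\sigma gh_\sigma^{-1}, & \text{for a symplectic group};\\
g, & \text{for an orthogonal group}.
\end{cases}
\]

\begin{lem}\label{weil}
For the standard twist of\/ $\rmO(V)\times\Sp(W)$, the module $\omega$ has multiplier $1$.
\end{lem}
\begin{proof}
A power of $\sgn$ does not affect the statement, so we work with the Weil representation $\omega$ of $\Sp(V\otimes W)$.
Write $h=1\otimes h_\sigma$; it commutes with $\rmO(V)$.
Let $S$ be the Schr\"odinger representation of the Heisenberg group on the functions $V\otimes Y\to\Qb$.
In it $V\otimes Y$ acts by translations, while $V\otimes X$ and the center act by multiplication by values of $\psi$.
Let $B_\sigma$ apply $\sigma$ to the values of a function.
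Then $B_\sigma B_\tau=B_{\sigma\tau}$ and
\[
B_\sigma S(v,z)B_\sigma^{-1}=S(hv,a_\sigma z)\qquad(v\in V\otimes W,\ z\in\F_q).
\]
Both $B_\sigma\omega(g)B_\sigma^{-1}$ and $\omega(hgh^{-1})$ therefore conjugate $S(hv,a_\sigma z)$ to
$S(hgv,a_\sigma z)$.
Because $S$ is irreducible, they differ by a linear character of $\Sp(V\otimes W)$.
An element $g$ of the unipotent radical of the stabilizer of $V\otimes X$ acts by multiplication by $\psi\circ Q_g$
for a quadratic form $Q_g$, and $Q_{hgh^{-1}}=a_\sigma Q_g$.
So the linear character is trivial on this radical.
The conjugates of the radical generate $\Sp(V\otimes W)$,
and hence $B_\sigma\omega(g)B_\sigma^{-1}=\omega(hgh^{-1})$ for all $g$.
\end{proof}

Let $\calg_\Q$ act on $\overline\F_q^\times$ through $\iota$, and put $(\sigma x)(\sigma\alpha)=x(\alpha)$.
Let $K_x$ be the fixed field of the stabilizer of $x$.
Note that $K_{-x}=K_x$, and that $K_x$ is unramified at $p$.

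\begin{prop}\label{galois}
For the standard twist and each of the three families, we have
\[
\sigma*\rho_{x,\Lambda_1,\Lambda_2}=\rho_{\sigma x,\Lambda_1,\Lambda_2}.
\]
\end{prop}
\begin{proof}
Let $\rho=\rho_{x,\Lambda_1,\Lambda_2}\in\cale(G,s)$,
and suppose that $\sigma$ raises the $|G|$-th roots of unity to the power $k$.
Then $\sigma R_{\mathbf T^*,s}=R_{\mathbf T^*,s^k}$ by the character formula, and $s,s^k$ have the same centralizer.
So $\rho\mapsto\mathfrak L_{s^k}(\sigma\rho)$ is a Lusztig correspondence for $s$.
Because $\sigma*\rho$ is $\sigma\rho$ or $(\sigma\rho)^c$, Proposition~\ref{pan} gives
\[
\sigma*\rho=\rho_{\sigma x,\Lambda_1',\Lambda_2'},
\]
where $\Lambda_i'=\Lambda_i$ if the defect is odd, and $\Lambda_i'\in\{\Lambda_i,\Lambda_i^\rmt\}$ if it is even.
This settles $\SO_{2n+1}$.
By Lemma~\ref{weil}, $\sigma*$ maps the partners of $\rho$ onto the partners of $\sigma*\rho$.
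\begin{enumerate}
\item Suppose that $G=\Sp_{2n}(q)$.
The third labels of the partners in (iii) have odd defect, so $\sigma*$ preserves them.
Hence $\calb(\Lambda_1')=\calb(\Lambda_1)$, and $\Lambda_1'=\Lambda_1$ by Lemma~\ref{symb}.
\item Suppose that $G=\rmO^\pm_{2n}(q)$.
The same argument with (iv) gives $\Lambda_2'=\Lambda_2$.
Applying this to $\rho\cdot\spn$ and using (i), we get $\Lambda_1'=\Lambda_1$.\qedhere
\end{enumerate}
\end{proof}

\begin{cor}\label{field}
Let $\rho=\rho_{x,\Lambda_1,\Lambda_2}$.
If $G$ is symplectic and $\Lambda_1$ is not degenerate, then $\Q(\rho)=K_x(\sqrt{q^*})$.
In all other cases $\Q(\rho)=K_x$.
\end{cor}
\begin{proof}
We have $\sigma\rho=(\sigma*\rho)^c$ if $G$ is symplectic and $\xi(a_\sigma)=-1$, and $\sigma\rho=\sigma*\rho$ otherwise.
Now use Proposition~\ref{galois}, Proposition~\ref{pan}(i) and (\ref{eq:gauss}).
\end{proof}

\section{Multiplicity One in Generalized Gelfand--Graev Representations}

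\subsection{Lusztig's criterion}
Let $\mathbf H$ be a connected reductive group over $\F_q$ with connected center,
whose adjoint quotient is simple of type $B$ or $D$.
For a rational unipotent element $u$, let $\Gamma_u$ be Kawanaka's generalized Gelfand--Graev character.
Let $\rho\in\cale(H,s)$, and let $1/n_\rho$ be the leading coefficient of its degree polynomial.
Let $\mathsf W$ be the Weyl group and $\mathsf W(s)$ the Weyl group of the centralizer of $s$.
The unipotent character corresponding to $\rho$ determines a family $\calf$ of characters of $\mathsf W(s)$
(\cf.~\cite{Lus84} chapter 4).
Let $E$ be the special character in $\calf\otimes\sgn$.
We normalize the Springer correspondence so that the regular class gives the trivial character.

The following is contained in \cite{Lus92} \S 10 and theorem 11.2.
That it holds for every odd $q$ is due to Taylor (\cf.~\cite{Tay16} theorem 14.10 and proposition 15.4).

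\begin{prop}[Lusztig, Taylor]\label{LT}
The truncated induction $j_{\mathsf W(s)}^{\mathsf W}(E)$ is the Springer character of a unipotent class $\calo$
with the trivial local system, the wave front set of $\rho$.
If the centralizer in $\mathbf H$ of an element of $\calo$ has exactly $n_\rho$ connected components,
then $\langle\rho,\Gamma_u\rangle=1$ for some rational $u\in\calo$.
\end{prop}

\subsection{Characters with full symbols}
We call a symbol \emph{$k$-full} if it is represented by two disjoint rows with union $\{0,1,\ldots,k-1\}$.
Such a symbol has rank $\lfloor k^2/4\rfloor$.
There is a $k$-full symbol of defect $\delta$ whenever $|\delta|\leq k$ and $\delta\equiv k\pmod2$,
and $C_\delta$ is $|\delta|$-full.

In this subsection we fix $x$, put $\lambda=\lambda(x)$, and let $(l_1,l_2,\ldots)$ be the transposed partition.
Let $k\geq\max(5,\lambda_1)$, so that $l_i=0$ for $i>k$.
Let $\Lambda$ be a $k$-full symbol whose defect is even or $\equiv1\pmod4$.
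Then $\rho=\rho_{x,\Lambda,\Lambda}$ is a character of $\SO(V)$ if $k$ is odd, and of $\rmO(V)$ if $k$ is even,
where $N=\dim V=k^2+2|\lambda|$.
Because $\Lambda$ is not degenerate, the restriction $\rho^\circ$ of $\rho$ to $\SO(V)$ is irreducible.

\begin{prop}\label{multone}
Put $m_i=k-i+l_i$ for $1\leq i\leq k$.
There is a unipotent element $u\in\SO(V)$ with Jordan blocks of sizes $2m_1+1,\ldots,2m_k+1$
such that $\langle\rho^\circ,\Gamma_u\rangle=1$.
\end{prop}
\begin{proof}
Let $\mathbf H$ be the special orthogonal group if $k$ is odd,
and the identity component of the similitude group if $k$ is even.
Let $\widetilde\rho\in\cale(H,\widetilde s)$ lie above $\rho^\circ$.
With $r=\lfloor k^2/4\rfloor$ we have
\[
\mathsf W(\widetilde s)=\prod_{\{\alpha,\alpha^{-1}\}}S_{|x(\alpha)|}\times\mathsf W_r\times\mathsf W_r,
\]
where $\mathsf W_r$ has type $B_r$ for odd $k$ and type $D_r$ for even $k$.
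The Frobenius map preserves each of the last two factors.
Deligne--Lusztig characters of $H$ restrict to those of $\SO(V)$,
so the family of $\widetilde\rho$ is read off from the label of $\rho$.
It is the product of the one-element families $\{x(\alpha)\}$ and two copies of the family $\calf_k$ of the $k$-full symbols.
A symbol with $k$ entries, all distinct, contributes $2^{\lfloor(k-1)/2\rfloor}$ to $n_{\widetilde\rho}$,
and a factor of type $A$ contributes $1$ (\cf.~\cite{Car} \S 13.8).
Thus
\begin{equation}\label{eq:n}
n_{\widetilde\rho}=4^{\lfloor(k-1)/2\rfloor}.
\end{equation}

We compute the wave front set by truncated induction in stages, through the subgroup
$S_{|\lambda|}\times\mathsf W_{2r}$.
\begin{enumerate}
\item The special symbol in $\calf_k$ has the even entries in one row and the odd entries in the other.
Its bi-partition consists of the two staircases
\[
(\lceil k/2\rceil-1,\ldots,2,1)\quad\text{and}\quad(\lfloor k/2\rfloor,\ldots,2,1).
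\]
The corresponding character $E_k$ of $\mathsf W_r$ satisfies $E_k\otimes\sgn=E_k$.
The character of $\mathsf W_{2r}$ obtained by doubling every part occurs in the induction of $E_k\otimes E_k$,
by the Littlewood--Richardson rule, and its $b$-invariant is twice that of $E_k$ (\cf.~\cite{GP} \S\S 5.5--5.6).
So it is the truncated induction of $E_k\otimes E_k$.

\item This character is the Springer character of the Jordan type $(1,3,\ldots,2k-1)$ in $\SO_{k^2}$.
Indeed, the rule in \cite{Car} \S 13.3 adds $i-1$ to the $i$-th part and gives $1,4,7,\ldots,3k-2$.
Halving the odd terms and the even terms separately, and rounding down, gives the rows $0,3,6,\ldots$ and $2,5,8,\ldots$.
The parts of the bi-partition are therefore $0,2,4,\ldots$ and $2,4,6,\ldots$, as required.

\item On the symmetric groups, tensoring with $\sgn$ transposes each $x(\alpha)$.
The truncated induction to $S_{|\lambda|}$ adds these transposes row by row, and gives $(l_1,l_2,\ldots)$.
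\end{enumerate}
By \cite{LS} theorem 3.5, the wave front set $\calo$ is induced from the class of
$\GL_{|\lambda|}\times\SO_{k^2}$ with Jordan types $(l_1,l_2,\ldots)$ and $(2k-1,\ldots,3,1)$.
The induction adds $2l_i$ to the $i$-th part, and no correction is needed because all the resulting parts are odd
(\cf.~\cite{Spa} II.7).
So $\calo$ has the $k$ distinct odd parts $2m_i+1$.

The component group of the centralizer in the full orthogonal group is then $\{\pm1\}^k$.
In $\mathbf H$ it has order $2^{k-1}$ for odd $k$.
For even $k$ it has order $2^{k-2}$, because $-1$ then lies in the connected center.
This agrees with (\ref{eq:n}), so $\widetilde\rho$ occurs exactly once in some $\Gamma_u$ of $H$
by Proposition~\ref{LT}.
That character is induced from the character $\Gamma_u$ of $\SO(V)$.
Hence some $H$-conjugate of $\rho^\circ$ occurs exactly once in the latter, and we replace $u$ by an $H$-conjugate.
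\end{proof}

\begin{cor}\label{base}
Suppose that $\rho=\rho_{x,\Lambda,\Lambda}$ as above is stable for the $(\spn,d)$-twist over $K$.
Then
\[
b_d(\rho)=\bigl(\rk\Lambda+N|\lambda|+c(\lambda)\bigr)\,(q^*,d).
\]
In particular, taking $d=1$ and $K=K_x$, we have $[\rho]=0$.
\end{cor}
\begin{proof}
By Lemma~\ref{rules}(ii), $b_d(\rho)=b_d(\rho^\circ)$.
Let $u$ be as in Proposition~\ref{multone}.
All its Jordan blocks are odd, so its associated cocharacter is the square of a rational cocharacter $t$ of the
special orthogonal group.
The weights of $t$ on the $i$-th block are $m_i,m_i-1,\ldots,-m_i$.
In this situation $\Gamma_u=\Ind_U^{\SO(V)}\varphi$,
where $U$ is the unipotent radical of the parabolic subgroup defined by $t$,
and $\varphi$ is $\psi$ composed with a linear form on the quotient of $U$ of $t$-weight one (\cf.~\cite{Tay16} \S 5).
So $\varphi(t(a)vt(a)^{-1})=\varphi(v)^a$ for $a\in\F_p^\times$ and $v\in U$.

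The spinor norm of $t(a)$ is its determinant on the sum of the positive weight spaces.
Hence $\spn(t(a))=\xi(a)^m$, where
\[
m=\sum_{i=1}^k\binom{m_i+1}{2}
=\binom{k+1}{3}+\sum_{i=1}^k(k-i)l_i+\sum_{i=1}^k\binom{l_i+1}{2}
=\binom{k+1}{3}+k|\lambda|-c(\lambda).
\]
Here we use that $\sum il_i$ is the sum of the column indices of the boxes of $\lambda$,
and $\sum\binom{l_i+1}{2}$ is the sum of their row indices.
Each of $\binom{k+1}{3}$ and $\rk\Lambda=\lfloor k^2/4\rfloor$ is odd exactly when $k\equiv2\pmod4$,
and $k\equiv N\pmod2$.
The corollary now follows from Lemma~\ref{whit}.
\end{proof}

\section{Brauer Classes and Finite Theta Correspondence}

\subsection{Vanishing of the twisted classes}

\begin{thm}\label{main}
Let $G$ be $\SO_{2n+1}(q)$, $\Sp_{2n}(q)$ or $\rmO^\pm_{2n}(q)$, with the standard twist.
Then $b(\rho_{x,\Lambda_1,\Lambda_2})=0$ in $\Br(K_x)$.
\end{thm}
\begin{proof}
Consider all the characters, of all the groups in the three families, whose first label is $x$ or $-x$.
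By Proposition~\ref{galois} they are stable over $K_x$.
Write $\rho\sim\rho'$ if $b(\rho)=\pm b(\rho')$.
This relation holds in each of the following situations.
\begin{enumerate}
\item $\rho'=\rho^c$ on a symplectic group, or $\rho'=\rho\cdot\spn$ on an orthogonal group.
Indeed, conjugation by $h_a$ for a non-square $a$, and the map $g\mapsto\spn(g)g$,
are automorphisms of the respective group algebras which commute with the twist.
\item $\rho,\rho'$ are characters of odd special orthogonal groups, and their labels differ by one box.
This follows from Proposition~\ref{pan}(ii) and Lemma~\ref{rules},
because $\mathbf 1$ and $\xi$ are afforded over $\Q$.
\item $\rho,\rho'$ are partners.
Here $b(\rho)+b(\rho')=0$ by Lemmas~\ref{weil} and~\ref{rules}.
\end{enumerate}
By Lemma~\ref{symb} and Proposition~\ref{pan}, every character of an even orthogonal group has a symplectic partner,
and every character of a symplectic group has an odd orthogonal partner.
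So by (3) it suffices to treat the family $\SO_{2n+1}$.
By (2) we may assume that both symbols are among the $Z_i:=C_{(-1)^i(2i+1)}$, $i\geq0$.

For $i\geq1$ put $\delta=(-1)^i2i$.
From the definition of $\calb$ we have $Z_{i-1}\in\calb(C_\delta)$ and $Z_i\in\calb(C_{-\delta})$.
So for $y=\pm x$ and any $\Lambda$ of defect $\equiv1\pmod4$, steps (3), (1), (3) give
\[
\rho^{\SO}_{y,\Lambda,Z_{i-1}}\sim\rho^{\Sp}_{-y,C_\delta,\Lambda}
\sim\rho^{\Sp}_{-y,C_{-\delta},\Lambda}\sim\rho^{\SO}_{y,\Lambda,Z_i},
\]
where the superscript indicates the family.
Multiplication by $\spn$ exchanges the two symbols, so the index of the first symbol can be raised as well.
Therefore our character is related to $\rho^{\SO}_{y,Z_i,Z_i}$ for every large $i$.
The symbol $Z_i$ is $(2i+1)$-full, so this last character has class $0$ by Corollary~\ref{base}.
\end{proof}

\subsection{Orthogonal groups and symplectic similitude groups}\label{s:split}

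\begin{proof}[Proof of Theorem~\ref{A}]
For $\SO_{2n+1}(q)$ and $\rmO^\pm_{2n}(q)$ the standard twist is trivial,
so the assertion follows from Theorem~\ref{main} and Corollary~\ref{field}.
It then holds for $\rmO_{2n+1}(q)=\SO_{2n+1}(q)\times\{\pm1\}$.
Two cases remain.
\begin{enumerate}
\item Suppose that $\rho^\circ\in\cale(\SO^\pm_{2n}(q))$, and put $K=\Q(\rho^\circ)$.
Let $\rho=\rho_{x,\Lambda_1,\Lambda_2}$ be a character of $\rmO^\pm_{2n}(q)$ above it.
Then $\calg_K$ preserves the set $\{\rho,\rho\cdot\sgn\}$, whose members have first label $x$.
So $K_x\subset K$ by Proposition~\ref{galois}.
Because $\rho^\circ$ occurs once in the restriction of $\rho$, Lemma~\ref{rules}(ii) gives $[\rho^\circ]=0$.

\item Suppose that $\widetilde\rho\in\cale(\GSp_{2n}(q))$, and put $K=\Q(\widetilde\rho)$.
Its restriction to $G=\Sp_{2n}(q)$ is $\rho$ or $\rho+\rho^c$, without multiplicity,
for some $\rho=\rho_{x,\Lambda_1,\Lambda_2}$.
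As in (1), $K_x\subset K$.
By Theorem~\ref{main}, a module $M$ affording $\rho$ has operators $B_\sigma$, $\sigma\in\calg_K$,
with multiplier $1$ for the standard twist.
Realize the induced module on the functions $f\colon\GSp_{2n}(q)\to M$ with $f(gy)=gf(y)$ for $g\in G$,
and put $(A_\sigma f)(y)=B_\sigma f(h_\sigma^{-1}y)$.
These operators preserve the space, commute with right translations, and satisfy $A_\sigma A_\tau=A_{\sigma\tau}$.
Because $\widetilde\rho$ occurs once in the induced module, $[\widetilde\rho]=0$.\qedhere
\end{enumerate}
\end{proof}

\section{Schur Indices for $\Sp_{2n}$}

\subsection{Removing the twist}
Let $G=\Sp_{2n}(q)$, $\rho=\rho_{x,\Lambda_1,\Lambda_2}\in\cale(G,s)$ and $K=\Q(\rho)$.
From the definition of $\Delta(s)$ and Corollary~\ref{field}, we have $\Delta(s)\in K_x\subset K$.
Let $R$ be a representation affording $\rho$.
Theorem~\ref{main} provides semilinear operators $B_\sigma$, $\sigma\in\calg_K$, such that
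\begin{equation}\label{eq:Bs}
B_\sigma R(g)B_\sigma^{-1}=R(h_\sigma gh_\sigma^{-1}),\qquad B_\sigma B_\tau=B_{\sigma\tau}.
\end{equation}
To find $[\rho]$, we correct them so that they commute with $G$.

\begin{lem}\label{case1}
If $\sqrt{q^*}\in K$, then (\ref{eq:B}) holds.
\end{lem}
\begin{proof}
By (\ref{eq:gauss}), $j(\sigma)$ is even for $\sigma\in\calg_K$.
The elements $g_\sigma=\gamma^{-j(\sigma)/2}h_\sigma$ lie in $G$, commute with all the $h_\tau$,
and satisfy $g_\sigma g_\tau=(-1)^{\kappa(\sigma,\tau)}g_{\sigma\tau}$.
By (\ref{eq:Bs}), the operators $R(g_\sigma)^{-1}B_\sigma$ commute with $G$ and have multiplier
$(-1)^{e\kappa(\sigma,\tau)}$.
So $[\rho]=eH_p$ by Lemma~\ref{cyclic}.
The other term in (\ref{eq:B}) vanishes because $q^*$ is a square in $K$.
\end{proof}

For the next case we use $\widetilde G=\GSp_{2n}(q)$.
Its dual group is $\mathrm{GSpin}_{2n+1}(q)$, with center $\F_q^\times$ and spinor norm $\Nm$.
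We need two standard facts (\cf.~\cite{DM} proposition 11.4.12, \cite{SFT} \S 2):
\begin{itemize}
\item there is an isomorphism $z\mapsto\hat z$ from $\F_q^\times$ onto the group of characters of $\widetilde G/G$
such that $\hat z\cdot\cale(\widetilde G,\widetilde s)=\cale(\widetilde G,z\widetilde s)$;
\item if $\widetilde s$ lifts $s$, then $\xi(\Nm\widetilde s)=(-1)^e$.
\end{itemize}
Let $1,\alpha_1^{\pm1},\ldots,\alpha_n^{\pm1}$ be the eigenvalues of $s$.
The eigenvalues of $\widetilde s$ on the spin module are
\begin{equation}\label{eq:spin}
\beta\prod_{i\in I}\alpha_i^{-1}\quad(I\subset\{1,\ldots,n\}),\qquad
\text{where }\beta^2=\Nm(\widetilde s)\,\alpha_1\cdots\alpha_n.
\end{equation}

\begin{lem}\label{case2}
If $-1$ is not an eigenvalue of $s$, i.e., if $\Lambda_1=C_0$, then (\ref{eq:B}) holds.
\end{lem}
\begin{proof}
We may assume that $n\geq1$.
Now $\rho^c=\rho$ and $\widetilde G/G$ is cyclic,
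so $R$ extends to a representation $\widetilde R$ of $\widetilde G$.
Its character $\widetilde\rho$ lies in $\cale(\widetilde G,\widetilde s)$ for some lift $\widetilde s$ of $s$.
For $\sigma\in\calg_K$, the representations $g\mapsto B_\sigma\widetilde R(g)B_\sigma^{-1}$ and
$g\mapsto\widetilde R(h_\sigma gh_\sigma^{-1})$ agree on $G$.
So there is $z_\sigma\in\F_q^\times$ such that
\begin{equation}\label{eq:ext}
B_\sigma\widetilde R(g)B_\sigma^{-1}=\hat z_\sigma(g)\,\widetilde R(h_\sigma gh_\sigma^{-1})
\qquad(g\in\widetilde G).
\end{equation}
The operators $A_\sigma=\widetilde R(h_\sigma)^{-1}B_\sigma$ commute with $G$,
and (\ref{eq:ext}) with $g=h_\tau$ gives
\[
A_\sigma A_\tau=\hat z_\sigma(h_\tau)^{-1}A_{\sigma\tau}.
\]
As $\gamma$ runs over the generators of $\F_q^\times$,
the map $z\mapsto\hat z(h_\gamma)$ runs over all the faithful linear characters of $\F_q^\times$.
We choose $\gamma$ so that this map is $\iota$.
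The multiplier is then $\iota(z_\sigma)^{-j(\tau)}$.

To identify $z_\sigma$, let $w$ be the sum of the images under $\iota$ of the eigenvalues (\ref{eq:spin}):
\[
w=\iota(\beta)\prod_{i=1}^n(1+\iota(\alpha_i)^{-1}).
\]
By the hypothesis, $w\neq0$.
Suppose that $\sigma$ raises the $|\widetilde G|$-th roots of unity to the power $k$.
Taking traces in (\ref{eq:ext}) gives $\sigma\widetilde\rho=\hat z_\sigma\widetilde\rho$,
so $\widetilde s^{\,k}$ is conjugate to $z_\sigma\widetilde s$.
Comparing their eigenvalues on the spin module, we get $\sigma(w)=\iota(z_\sigma)w$.
Hence the multiplier is $(\sigma(w)/w)^{-j(\tau)}$, and $[\rho]=\langle w^{q-1}\rangle$ by Lemma~\ref{cyclic}.

If exactly $r$ of the $\alpha_i$ are equal to $1$, then $w^2=\iota(\Nm\widetilde s)\,4^r\Delta(s)$.
So
\[
w^{q-1}=(-1)^e\bigl(4^r\Delta(s)\bigr)^{(q-1)/2},
\]
and Lemma~\ref{cyclic} gives (\ref{eq:B}).
\end{proof}

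\begin{proof}[Proof of Theorem~\ref{B}]
If $\Lambda_1$ is not degenerate, then Lemma~\ref{case1} applies by Corollary~\ref{field}.
By Lemma~\ref{case2}, it remains to treat a degenerate $\Lambda_1$ of rank $m>0$.
Note that $m$ is even.
Put $G_0=\Sp_{2n-2m}(q)$ and $\rho_0=\rho_{x,C_0,\Lambda_2}\in\cale(G_0)$.
By Proposition~\ref{pan}(ii), $\rho$ occurs in the parabolic induction of $\xi^{\otimes m}\otimes\rho_0$,
and $\rho_0$ is the only irreducible character of $G_0$ with this property.
The characters $\rho$ and $\rho_0$ have the same field $K_x$ and the same $\Delta$.
They have the same $e$, because $\xi(-1)^m=1$.
So by Lemma~\ref{case2} it suffices to show that $[\rho]=[\rho_0]$.

Let $(L_0,\zeta_0)$ be the cuspidal support of $\rho_0$, and $\mathsf W_0$ its relative Weyl group.
Because $-1$ is not an eigenvalue of the semisimple parameter of $\rho_0$,
no factor $\GL_1(q)$ of $L_0$ carries the character $\xi$.
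So the relative Weyl group of $\xi^{\otimes m}\otimes\zeta_0$ is $\mathsf W(B_m)\times\mathsf W_0$ in $G$,
and it is $S_m\times\mathsf W_0$ in $L=\GL_m(q)\times G_0$.
By the comparison theorem of Howlett and Lehrer (\cf.~\cite{GM} theorem 3.2.7),
the parabolic induction from $L$ to $G$ corresponds in these series to the induction between these two groups.

Let $\rho$ correspond to $E_{[\mu;\nu]}\otimes E_0$.
The character of $S_m$ labelled by $(\mu_1+\nu_1,\mu_2+\nu_2,\ldots)$ occurs exactly once in $E_{[\mu;\nu]}$,
by the Littlewood--Richardson rule.
Hence $\rho$ occurs exactly once in the parabolic induction of some $\pi\otimes\rho_0'\in\cale(L)$,
where $\pi$ is in the principal series of $\xi^{\otimes m}$.
By the uniqueness noted above, $\rho_0'=\rho_0$.
The character $\pi$ is $\xi\circ\det$ times a unipotent character of $\GL_m(q)$, so it is afforded over $\Q$.
Lemma~\ref{rules} now gives $[\rho]=[\rho_0]$.
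\end{proof}

\subsection{Local indices and examples}

\begin{cor}\label{local}
Keep the notation of Theorem~\ref{B}, and let $v$ be a place of $K=\Q(\rho)$.
\begin{enumerate}
\item[(i)] If $v$ is real, the local index is $2$ if and only if $e=1$.
\item[(ii)] If $v$ is finite and prime to $p$, the local index is $2$ if and only if $q^*$ is not a square in $K_v$
and $\Delta(s)$ has odd valuation at $v$.
\item[(iii)] If $v$ divides $p$, the local index is $2$ if and only if $e[K_v:\Q_p]+e'$ is odd.
Here $e'=1$ if $\sqrt{q^*}\notin K$ and $\Delta(s)$ is not a square modulo $v$, and $e'=0$ otherwise.
\end{enumerate}
In particular, if $q$ is a square, all the Schur indices of\/ $\PSp_{2n}(q)$ are $1$.
\end{cor}
\begin{proof}
We evaluate the Hilbert symbol of $q^*$ and $\Delta(s)$.
For (i), $\Delta(s)$ is totally positive.
For (ii), $K_v(\sqrt{q^*})$ is unramified over $K_v$, since $q^*\equiv1\pmod4$.
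For (iii), $\Delta(s)$ is a unit at $v$.
If $\sqrt{q^*}\notin K$, then $q$ is not a square and $K=K_x$ is unramified at $p$, so $q^*$ has odd valuation.
\end{proof}

\begin{cor}\label{all}
Every quaternion division algebra $D$ over $\Q$ represents the class of a rational-valued irreducible character of
some $\Sp_{2n}(p)$.
If $D$ is indefinite, the character can be taken on the simple group $\PSp_{2n}(p)$.
\end{cor}
\begin{proof}
Let $\Sigma$ be the set of finite primes at which $D$ is ramified.
By Dirichlet's theorem there is a prime $p\equiv1\pmod4$ outside $\Sigma$ which is a non-square in $\Q_\ell$
for every $\ell\in\Sigma$.
Let $P=\prod_{\ell\in\Sigma}\Phi_{2\ell}$, where $\Phi_m$ is the $m$-th cyclotomic polynomial.
Let $x$ take the value $(1)$ at the roots of $P$ and be empty elsewhere, and put $\rho=\rho_{x,C_0,C_1}$.
Then $\Q(\rho)=\Q$ and $\Delta(s)=P(-1)=\prod_{\ell\in\Sigma}\ell$.

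By (\ref{eq:spin}), the trace of $\widetilde s$ on the spin module is an element of $\F_p$ whose square is
$\Nm(\widetilde s)P(-1)$.
So $e=1$ if and only if $\Delta(s)$ is not a square modulo $p$.
By Corollary~\ref{local}, the finite primes at which $[\rho]$ is ramified are exactly those in $\Sigma$.
Hence $[\rho]$ is the class of $D$, and $e=0$ if $D$ is indefinite.
\end{proof}

\begin{exam}
The table lists some of the rational-valued characters $\rho_{x,C_0,C_1}$, with $P$ as in the last proof.
The first three rows agree with \cite{Jan}.
\[
\begin{tabular}{cc|cccc}
\toprule
$G$ & $P$ & $\rho(1)$ & $e$ & $\Delta(s)$ & ramified places \\
\midrule
$\Sp_2(3)$ & $\Phi_4$ & $2$ & $1$ & $2$ & $2,\infty$ \\
$\Sp_2(5)$ & $\Phi_6$ & $4$ & $1$ & $3$ & $3,\infty$ \\
$\Sp_2(5)$ & $\Phi_4$ & $6$ & $1$ & $2$ & $2,\infty$ \\
$\Sp_4(3)$ & $\Phi_{10}$ & $64$ & $1$ & $5$ & $5,\infty$ \\
$\Sp_4(5)$ & $\Phi_4\Phi_6$ & $624$ & $0$ & $6$ & $2,3$ \\
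\bottomrule
\end{tabular}
\]
\end{exam}

\section{Schur Indices for $\Omega^\pm_N$}

\subsection{The twist by the spinor character}
Let $G$ be $\SO_N(q)$ for odd $N$, and $\rmO^\pm_N(q)$ for even $N$, with the $(\spn,d)$-twist over $K$.
Suppose that
\begin{equation}\label{eq:anti}
\sigma x=(-1)^{\eta(\sigma)}x\qquad\text{for all }\sigma\in\calg_K.
\end{equation}
By Propositions~\ref{galois} and~\ref{pan}(i), every character $\rho_{x,\Lambda,\Lambda}$ is then stable.
The formula in Corollary~\ref{base} extends to all of them.

\begin{prop}\label{spinor}
Assume (\ref{eq:anti}), and put $\lambda=\lambda(x)$.
For every $\rho_{x,\Lambda,\Lambda}\in\cale(G)$ we have
\[
b_d(\rho_{x,\Lambda,\Lambda})=\bigl(\rk\Lambda+N|\lambda|+c(\lambda)\bigr)\,(q^*,d).
\]
\end{prop}
\begin{proof}
Let $\theta$ be the irreducible character of $\GL_2(q)$ parabolically induced from $\mathbf 1\otimes\xi$.
It is rational-valued and is fixed under multiplication by $\xi\circ\det$,
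so it is stable for the $(\xi\circ\det,d)$-twist.
It occurs once in the Gelfand--Graev character.
Lemma~\ref{whit} with $t(a)=\mathrm{diag}(a,1)$ gives $b_d(\theta)=(q^*,d)$.

Let $\Lambda'$ be obtained from $\Lambda$ by adding one box.
By Proposition~\ref{pan}(ii), applied twice, $\rho_{x,\Lambda',\Lambda'}$ occurs exactly once in the parabolic induction
of $\theta\otimes\rho_{x,\Lambda,\Lambda}$ from $\GL_2(q)\times G$.
So by Lemma~\ref{rules},
\[
b_d(\rho_{x,\Lambda',\Lambda'})=b_d(\rho_{x,\Lambda,\Lambda})+(q^*,d).
\]
In this step $\rk\Lambda$ increases by $1$ and $N$ increases by $4$.
Hence the asserted formula holds for $\Lambda'$ if and only if it holds for $\Lambda$.
All the symbols of a given defect $\delta$ are obtained from $C_\delta$ by adding boxes.
They include a $k$-full symbol for every large $k\equiv\delta\pmod2$,
and for that symbol the formula is Corollary~\ref{base}.
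\end{proof}

\subsection{Restriction to the kernel of the spinor norm}

\begin{proof}[Proof of Theorem~\ref{C}]
The subgroup $\Omega^\pm_N(q)$ has index two in $\SO^\pm_N(q)$,
so $\pi$ occurs exactly once in the restriction of $\rho^\circ$.
Hence (i) follows from Theorem~\ref{A} and Lemma~\ref{rules}(ii).

Suppose that $\Q(\rho^\circ)\not\subset K$.
Then $\rho^\circ$ is not induced from $\pi$, so $\rho^\circ$ and $\rho^\circ\cdot\spn$ are the two extensions of $\pi$,
and $\calg_K$ permutes them nontrivially.
Thus $\Q(\rho^\circ)=K(\sqrt d)$ for some $d$, and $\sigma\rho^\circ=\rho^\circ\cdot\spn^{\eta(\sigma)}$.
This says that $\rho^\circ$ is stable for the $(\spn,d)$-twist.

Let $\rho=\rho_{x,\Lambda_1,\Lambda_2}$ be $\rho^\circ$ itself if $N$ is odd,
and a character of $\rmO^\pm_N(q)$ above $\rho^\circ$ if $N$ is even.
For $\sigma\in\calg_K$, the characters $\sigma\rho$ and $\rho\cdot\spn^{\eta(\sigma)}$ both lie above $\sigma\rho^\circ$.
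So they are equal, or else $N$ is even and they differ by $\sgn$.
Comparing the labels by Propositions~\ref{galois} and~\ref{pan}(i), we obtain (\ref{eq:anti}).
Taking $\eta(\sigma)=1$, we also find that $\Lambda_1=\Lambda_2$, or else $N$ is even and $\Lambda_1=\Lambda_2^\rmt$.
In the second case we conjugate $\pi$, $\rho^\circ$ and $\rho$ by a similitude with non-square factor.
This transposes $\Lambda_1$ and changes none of $K$, $d$, $[\pi]$, $\lambda$, $r$.
So we may assume that $\rho=\rho_{x,\Lambda,\Lambda}$, where $\rk\Lambda=r$.

The $(\spn,d)$-twist restricts to the trivial twist on $\Omega^\pm_N(q)$.
Applying Lemma~\ref{rules}(ii) twice, we get $[\pi]=b_d(\rho^\circ)=b_d(\rho)$,
and (ii) follows from Proposition~\ref{spinor}.
\end{proof}

\begin{exam}
Let $q\equiv3\pmod4$, and let $s\in\SO^-_6(q)$ satisfy $s^2=-1$.
Its centralizer is $\mathrm U_3(q)$, so its series consists of three characters $\rho^\circ$,
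labelled by the partitions $\lambda$ of $3$.
The element $s^{-1}=-s$ is not conjugate to $s$ in $\SO^-_6(q)$, because the two eigenspaces have odd dimension.
So each $\rho^\circ$ has field $\Q(\sqrt{-1})$ and restricts to a rational-valued irreducible character $\pi$ of
$\Omega^-_6(q)$.
Here $r=0$, $d=-1$ and $(q^*,d)=H_p$, so $[\pi]=c(\lambda)H_p$.
The Schur index is $2$ for $\lambda=(3)$ and $(1,1,1)$, and it is $1$ for $\lambda=(2,1)$.
Thus for $\Omega^\pm_N(q)$, unlike $\Sp_{2n}(q)$,
the Brauer class is not determined by the Lusztig series and the field of values.
\end{exam}

\end{document}
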